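\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Fourier restriction to surfaces in $\R^4$]{Sharp affine Fourier restriction to polynomial and analytic surfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full range of Fourier restriction estimates with affine surface measure for two-dimensional polynomial surfaces in $\R^4$, with constants depending only on the degree and the exponent. The same range holds for compact analytic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

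This article concerns the restriction of the Fourier transform to a two-dimensional surface $\Gamma:\Omega\subset\R^2\to\R^4$. The model surfaces are the product of two parabolas and the complex parabola. For both, restriction is bounded from $L^r$ to $L^s$ when $r<\frac43$ and $r'=3s$. If the curvature of $\Gamma$ degenerates, the valid exponents for Euclidean surface measure depend on how it degenerates. Affine surface measure is designed to remove this dependence.

To define it, set $P=\partial_1\Gamma\wedge\partial_2\Gamma\in\wedge^2\R^4$, and equip $\wedge^2\R^4$ with the symmetric form of signature $(3,3)$ given by $a\wedge b=\ip ab\,e_1\wedge e_2\wedge e_3\wedge e_4$. The affine surface measure is $d\mu=\lambda_\Gamma\,du$, where
$$
\lambda_\Gamma=|\Delta_\Gamma|^{1/6},\qquad \Delta_\Gamma=\det\big(\ip{\partial_aP}{\partial_bP}\big)_{a,b=1,2}.
$$
For a graph $\Gamma=(u_1,u_2,\phi,\psi)$,
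$$
\Delta_\Gamma=4(\phi_{11}\psi_{12}-\phi_{12}\psi_{11})(\phi_{12}\psi_{22}-\phi_{22}\psi_{12})-(\phi_{11}\psi_{22}-\phi_{22}\psi_{11})^2.
$$
Thus $\lambda_\Gamma=|\phi''(u_1)\psi''(u_2)|^{1/3}$ for a product of plane curves, and $\lambda_\Gamma=2^{1/3}|F''|^{2/3}$ for the graph of a holomorphic function $F$.

Restriction estimates for $\mu$ on the line $r'=3s$ are invariant under reparametrizations and affine maps. A basic question of the affine restriction program (see \cite{Gr2,Ob}) is whether they hold, uniformly and in the range of the models, as soon as oscillation of the surface is excluded. For polynomial curves, Stovall \cite{St} showed that they do. We answer the question for surfaces in $\R^4$.

\begin{theorem}\label{T:main}
Suppose that
\begin{equation}\label{E:range}
1\le r<\tfrac43,\qquad r'=3s.
\end{equation}
For each $N$ there is a constant $C_{N,r}$ such that
\begin{equation}\label{E:main}
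\|\widehat g\circ\Gamma\|_{L^s(\lambda_\Gamma du)}\le C_{N,r}\|g\|_{L^r(\R^4)}
\end{equation}
for every polynomial map $\Gamma:\R^2\to\R^4$ of degree at most $N$ and every Schwartz function $g$.

More generally, given a family of $C^3$ maps $\Gamma:\Omega\to\R^4$, with $\Omega\subset\R^2$ open, that is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, the estimate \eqref{E:main} holds with a constant depending only on $r$ and the family.
\end{theorem}

The second statement covers algebraic surfaces of bounded degree, compact pieces of analytic surfaces, and flat examples built from $e^{-1/t}$. Neither condition in \eqref{E:range} can be relaxed: the equality is forced by dilations, and the inequality is necessary for every $\Gamma$ with $\lambda_\Gamma\not\equiv0$. Smoothness alone does not give \eqref{E:main}, as one sees from the product of a parabola with Sj\"olin's oscillating curve \cite{Sj}. The uniformity in the theorem does, however, give a local estimate for all smooth surfaces.

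\begin{corollary}\label{C}
Let $\Gamma$ be $C^\infty$ near a closed square $K\subset\R^2$, with $\lambda_\Gamma\not\equiv0$ on $K$, and let $1\le r,s\le\infty$. If $\Gamma$ is real-analytic, then
\begin{equation}\label{E:cor}
\|\widehat g\circ\Gamma\|_{L^s(K,\mu)}\le C\|g\|_{L^r(\R^4)}
\end{equation}
holds if and only if $r<\frac43$ and $r'\ge3s$. Without analyticity, \eqref{E:cor} holds in this range for $g$ supported in a ball of radius $R\ge1$, with $C=C_{\Gamma,K,r,s,\eps}R^\eps$ for every $\eps>0$.
\end{corollary}

\subsection*{Prior results}
Uniform affine restriction theory began with Sj\"olin's theorem on convex plane curves \cite{Sj}. For curves in $\R^d$, Drury \cite{Dr} found the sharp range in the nondegenerate case. Dendrinos--Wright \cite{DW} obtained uniform bounds for polynomial curves in a smaller range, and Stovall \cite{St} obtained them in the whole range. For surfaces in $\R^3$, affine estimates of Stein--Tomas type were proved by Carbery--Kenig--Ziesler \cite{CKZ} for homogeneous polynomials and, up to the endpoint, by Li \cite{Li} for all smooth surfaces.

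Restriction to submanifolds of half the ambient dimension goes back to Prestini \cite{Pr} and Christ \cite{Ch}, who worked under nondegeneracy hypotheses. Affine measures on general submanifolds were studied by Oberlin \cite{Ob} and Gressman \cite{Gr2}. The closest predecessors of Theorem~\ref{T:main} concern two special classes. Products of plane curves are covered by iterating Sj\"olin's theorem, and complex polynomial curves were treated by Bak--Ham \cite{BH} and de Dios Pont \cite{dD}. In both classes the problem is essentially one about a single real or complex variable. We know of no earlier result giving the range \eqref{E:range} for general polynomial or analytic surfaces in $\R^4$.

\subsection*{Outline of proof}
The plan is that of Stovall \cite{St}. She proves a uniform estimate, with the help of a compactness argument, on pieces where the torsion has a fixed size. She then shows that pieces at distant scales interact weakly, and uses this to sum.

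In Section~\ref{S:local} we prove the local estimate. The torsion is replaced by an affine-invariant measure of the transversality of two tangent planes. Compactness is applied to the set of tangent planes, and the conclusion feeds a broad--narrow induction in the manner of Bourgain--Guth \cite{BG}.

The scales of a surface are not linearly ordered, so we have no analogue of the Littlewood--Paley decomposition used in \cite{St}. In Section~\ref{S:conc} we extract the relevant pieces from the function itself. Each piece comes with an element of $SL_4(\R)$, which serves as its scale.

In Section~\ref{S:sum} we show that pieces with distant scales interact weakly, and we sum them by a sparse decomposition like the one in Tao's $\eps$-removal lemma \cite{Tao}. Section~\ref{S:cor} contains the proof of Corollary~\ref{C}.

\subsection*{The extension operator and other conventions}
Fix a definable family as in Theorem~\ref{T:main}; the polynomial maps of degree at most $N$ form one. We may assume that the family is closed under $\Gamma\mapsto c\Gamma$, $c>0$. After shrinking the domains, we may also assume that $\lambda=\lambda_\Gamma>0$ on $\Omega$. Put
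$$
\E f(x)=\int_\Omega e^{ix\cdot\Gamma(u)}f(u)\,d\mu(u).
$$
The case $r=1$ is trivial, so by duality we must prove
\begin{equation}\label{E:ext}
\|\E f\|_{L^q(\R^4)}\lesssim\|f\|_{L^p(\mu)},\qquad q=3p',\quad 4<q<\infty.
\end{equation}
Implicit constants, and $O(1)$ terms, depend only on the family and the exponents. It suffices to consider $f$ supported in compact subsets of $\Omega$. Accordingly, all sets $E,F\subset\Omega$ below are measurable and relatively compact in $\Omega$.

Sets described by first-order formulas in terms of $\Gamma$, its derivatives and further real parameters again form definable families. We use the following facts about such families.

\begin{enumerate}
\item[(O1)] The finite members of a definable family have $O(1)$ elements. A map with finite fibers is injective on each piece of a partition of its domain into $O(1)$ definable sets. In particular, a $C^1$ map between open subsets of $\R^k$ takes each value at $O(1)$ points of nonzero Jacobian \cite{vdD}.
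\item[(O2)] Each member is a disjoint union of $O(1)$ cells, which are connected real-analytic submanifolds and themselves lie in definable families \cite{DM}. The usual dimension formula for fibers holds, and $\dim(\overline X\setminus X)<\dim X$ for $X\neq\emptyset$. A planar set of dimension at most one is a union of $O(1)$ points and monotone arcs \cite{vdD}.
\item[(O3)] Given a definable family of nonempty compact subsets of a fixed ball, each of dimension at most $2$, its closure in the Hausdorff metric is a definable family of sets of dimension at most $2$ \cite{vdD2,KPV}.
\end{enumerate}

\section{Uniform restriction to narrow sets}\label{S:local}

Normalize the tangent planes by setting $T=P/\lambda$, and define
$$
D(u,v)=|\ip{T(u)}{T(v)}|=\frac{|\det(\partial_1\Gamma(u),\partial_2\Gamma(u),\partial_1\Gamma(v),\partial_2\Gamma(v))|}{\lambda(u)\lambda(v)}.
$$
We call $E\subset\Omega$ \emph{$\Lambda$-narrow} if $D\le\Lambda$ on $E\times E$. The goal of this section is the following estimate.

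\begin{theorem}\label{T:local}
Let $4<q<\infty$ and $\Lambda>0$. If $f$ vanishes outside a $\Lambda$-narrow set, then
\begin{equation}\label{E:local}
\|\E f\|_{L^q}\lesssim\Lambda^{1-4/q}\|f\|_{L^q(\mu)}.
\end{equation}
\end{theorem}

Since $P\wedge P=0$, we have $\ip PP=\ip P{\partial_aP}=0$. It follows that
\begin{equation}\label{E:T}
\ip TT=0,\qquad \lambda=\big|\det\big(\ip{\partial_aT}{\partial_bT}\big)\big|^{1/2}.
\end{equation}
If $F$ is supported where $D\ne0$, the pushforward of $F\,d\mu\,d\mu$ under $(u,v)\mapsto\Gamma(u)+\Gamma(v)$ has density
\begin{equation}\label{E:density}
\xi\longmapsto\sum_{\Gamma(u)+\Gamma(v)=\xi}\frac{F(u,v)}{D(u,v)}.
\end{equation}
By (O1), this sum has $O(1)$ nonzero terms.

Let $\R^{3,3}$ be $\R^6$ with the form $\ip ab=\sum_{j\le3}a_jb_j-\sum_{j>3}a_jb_j$, and let $\mathcal B$ be its closed Euclidean ball of radius $4$ about the origin. Both here and in $\wedge^2\R^4$, $|\ip ab|\le|a||b|$. A set $S$ is \emph{$\eta$-isotropic} if $|\ip ab|\le\eta$ for all $a,b\in S$, and \emph{isotropic} if this holds with $\eta=0$.

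\begin{lemma}\label{L:norm}
Let $E$ be $\Lambda$-narrow. There is a linear map $L:\wedge^2\R^4\to\R^{3,3}$, preserving the forms, such that $Y=\Lambda^{-1/2}LT$ maps $E$ into $\mathcal B$. Moreover,
\begin{equation}\label{E:minors}
\lambda\le4\Lambda\max_{j<l}\Big|\det\frac{\partial(Y_j,Y_l)}{\partial(u_1,u_2)}\Big|\quad\text{on }\Omega,
\end{equation}
and $\mu(E)\lesssim\Lambda$.
\end{lemma}

\begin{proof}
The set $\Lambda^{-1/2}T(E)$ is bounded and $1$-isotropic. Let $K$ be the closed symmetric convex hull of this set and a small ball, so small that $K$ is $2$-isotropic. By John's theorem, there is a centered ellipsoid $K_0$ with $K_0\subset K\subset\sqrt6K_0$.

Choose a basis $(b_j)$ that is orthonormal for $K_0$ and diagonalizes the form. The numbers $\kappa_j=\ip{b_j}{b_j}$ satisfy $0<|\kappa_j|\le2$, and we may order them so that the first three are positive. Then $L(\sum a_jb_j)=(|\kappa_j|^{1/2}a_j)_j$ preserves the forms, and $|La|^2\le12$ for $a\in K$.

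By \eqref{E:T}, $\lambda=\Lambda|\det(\ip{\partial_aY}{\partial_bY})|^{1/2}$. By the Cauchy--Binet formula, this determinant is a signed sum of the squares of the fifteen minors in \eqref{E:minors}. This proves \eqref{E:minors}. Each map $(Y_j,Y_l)$ sends $E$ into $[-4,4]^2$, so the area formula and (O1) give $\mu(E)\lesssim\Lambda$.
\end{proof}

Let $\mathcal Z$ be the Hausdorff closure of the collection of nonempty sets $\overline{Y(\Omega)\cap\mathcal B}$, as $\Gamma$, $L$ and $\Lambda$ vary. By (O3), it is a compact definable family of sets of dimension at most $2$. By \eqref{E:T}, all of its members lie in the null cone $\{\ip aa=0\}$.

The next lemma is the main geometric step. It is essential that $M$ does not depend on $\eta$.

\begin{lemma}\label{L:cover}
There is a constant $M$ with the following property. For every $0<\eta<1$ there is $0<\delta\le\eta$ such that each $Z\in\mathcal Z$ admits a finite collection $\mathcal U$ of subsets of $\R^{3,3}$ for which
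\begin{enumerate}
\item[(a)] every member of $\mathcal U$ is $\eta$-isotropic;
\item[(b)] no point lies in more than $M$ members of $\mathcal U$;
\item[(c)] every $\delta$-isotropic subset of $Z$ is covered by at most $M$ members of $\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first fix $Z$ and construct compact sets that satisfy (a) with $\eta/2$ in place of $\eta$, satisfy (b), and satisfy (c) for isotropic subsets. An isotropic set spans an isotropic subspace, so for (c) it is enough to cover $Z\cap W$ for each isotropic subspace $W$. We identify subspaces with their Euclidean orthogonal projections, viewed as points of $\R^{36}$.

Let $\rho>0$ be small, and partition $Z$ into $O(1)$ cells $\Sigma$. We repeatedly use the identity theorem in the following form: a nonempty relatively open subset of a cell spans the same subspace as the cell.

Begin by putting into $\mathcal U$ the closed cubes of the $\rho$-grid in $\R^6$ that meet $Z$. They are $O(\rho)$-isotropic because $Z$ lies in the null cone. Also put in the closure of each isotropic cell.

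If $\Sigma$ is not isotropic, then $\Sigma\cap W$ has smaller dimension than $\Sigma$ for every isotropic $W$. In particular, when $\dim\Sigma=1$, the set $\Sigma\cap W$ has $O(1)$ points and is covered by $O(1)$ cubes. Cells of dimension zero are isotropic.

It remains to treat a two-dimensional cell $\Sigma$ that is not isotropic. The set
$$
\Sigma_0=\{a\in\Sigma:\ip ab=0\text{ for all }b\in\Sigma\}
$$
is isotropic, and we put its closure into $\mathcal U$. Let $\mathcal I$ be the set of pairs $(a,W)$ such that $a\in\Sigma\setminus\Sigma_0$, $W$ is an isotropic subspace containing $a$, and
$$
\big(\Sigma\cap W\cap B(a,t)\big)\setminus\{a\}\ \text{ spans }W\text{ for every }t>0.
$$
This set is definable, uniformly in $Z$.

We claim that the fibers of $\mathcal I$ over $\Sigma$ are finite. Fix $a\in\Sigma\setminus\Sigma_0$, and let $a^\perp$ be its orthogonal complement for the form. Then $(\Sigma\cap a^\perp)\setminus\{a\}$ has dimension at most one, so it is a finite union of points and analytic arcs $C_j$. Suppose that $(a,W)\in\mathcal I$. Then $W\subset a^\perp$, and each $C_j$ either lies in $W$ or meets it in a finite set. Taking $t$ small, we see that $W$ is the span of those $C_j$ that lie in $W$ and have $a$ in their closure. This leaves finitely many possibilities for $W$, as claimed.

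Hence $\dim\mathcal I\le2$, and $\dim(\overline{\mathcal I}\setminus\mathcal I)\le1$. The set $X$ of points $a$ over which $\overline{\mathcal I}$ has an infinite fiber therefore has dimension at most zero. By (O1), $X$ has $O(1)$ elements, and every other fiber of $\overline{\mathcal I}$ has $O(1)$ elements.

For each closed cube $Q$ of the $\rho$-grid in $\R^{36}$, put into $\mathcal U$ the compact set
$$
K_Q=\{a:(a,W)\in\overline{\mathcal I}\text{ for some }W\in Q\}\setminus\bigcup_{a'\in X}B(a',\rho),
$$
where the balls are open. Only finitely many $K_Q$ are nonempty, and each point lies in $O(1)$ of them. If $(a,W)\in\overline{\mathcal I}$, then $a\in W\cap\mathcal B$ and $W$ is isotropic. Two subspaces in $Q$ are within $O(\rho)$ of each other, so $K_Q$ is $O(\rho)$-isotropic.

Now let $W$ be any isotropic subspace. By (O2), $\Sigma\cap W$ is a union of $O(1)$ points and analytic arcs. Let $C$ be one of the arcs and let $W_C\subset W$ be its span. Then $(a,W_C)\in\mathcal I$ for all $a\in C\setminus\Sigma_0$. Choosing $Q\ni W_C$, we get
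$$
C\subset\overline{\Sigma_0}\cup K_Q\cup\bigcup_{a'\in X}B(a',\rho).
$$
The part of $Z$ in each ball is covered by $O(1)$ cubes. Thus $Z\cap W$ is covered by $O(1)$ members of $\mathcal U$. None of these $O(1)$ bounds depends on $Z$ or $\rho$, and they determine $M$. Taking $\rho$ small completes the construction.

Next, replace the members of $\mathcal U$ by open neighborhoods, small enough that (a) and (b) hold. We claim that there is $\delta_Z>0$ such that this collection satisfies (c), with $\delta=\delta_Z$, for every $Z'\in\mathcal Z$ within Hausdorff distance $\delta_Z$ of $Z$.

If not, there are $Z_n\to Z$ and $\frac1n$-isotropic sets $S_n\subset Z_n$ that cannot be covered by $M$ members of $\mathcal U$. Along a subsequence, $\overline{S_n}$ converges to a compact isotropic set $S\subset Z$. The $M$ open sets that cover $S$ then cover $S_n$ for large $n$, a contradiction.

Since $\mathcal Z$ is compact, finitely many of these neighborhoods cover it. We take $\delta$ to be the minimum of $\eta$ and the corresponding numbers $\delta_Z$.
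\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Fix $\Gamma$, a ball $B\subset\R^4$ and $\Lambda_0>0$. Let $\mathbf A$ be the least constant such that
$$
\|\E f\|_{L^q(B)}\le\mathbf A\,\Lambda^{1-4/q}\|f\|_{L^q(\mu)}
$$
whenever $\Lambda\le\Lambda_0$ and $f$ vanishes outside a $\Lambda$-narrow set. It is finite, since Lemma~\ref{L:norm} gives $\|\E f\|_\infty\lesssim\Lambda^{1-1/q}\|f\|_q$. We must bound $\mathbf A$ independently of $\Gamma$, $B$ and $\Lambda_0$.

Let $f$ vanish outside a nonempty $\Lambda$-narrow set $E$, with $\Lambda\le\Lambda_0$. Take $Y$ from Lemma~\ref{L:norm}, and apply Lemma~\ref{L:cover} to $Z=\overline{Y(\Omega)\cap\mathcal B}$, with $\eta\le\frac12$ to be chosen.

Partition $\R^6$ into cubes $\theta$ of side $\delta/40$. Keep the $O(\delta^{-6})$ cubes for which $E_\theta=E\cap Y^{-1}(\theta)$ is nonempty. Choose $y_\theta\in Y(E_\theta)$, and set $f_\theta=f\chi_{E_\theta}$. For $u\in E_\theta$ and $v\in E_{\theta'}$,
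\begin{equation}\label{E:approx}
\big|\Lambda^{-1}D(u,v)-|\ip{y_\theta}{y_{\theta'}}|\big|\le\delta/2.
\end{equation}
Call $\theta,\theta'$ transversal if $|\ip{y_\theta}{y_{\theta'}}|>\delta$, and put
$$
b(x)=\max_{\theta,\theta'\text{ transversal}}|\E f_\theta(x)\,\E f_{\theta'}(x)|^{1/2},
$$
with $b=0$ if there are no transversal pairs.

For a transversal pair, $D\ge\delta\Lambda/2$ on $E_\theta\times E_{\theta'}$. Thus \eqref{E:density}, Cauchy--Schwarz and Plancherel give
$$
\|\E f_\theta\,\E f_{\theta'}\|_2^2\lesssim(\delta\Lambda)^{-1}\|f\|_2^4.
$$
We also have $b\le\|f\|_1$. By H\"older's inequality and $\mu(E)\lesssim\Lambda$,
\begin{equation}\label{E:broad}
\|b\|_q^q\lesssim_\delta\Lambda^{-1}\|f\|_2^4\|f\|_1^{q-4}\lesssim\Lambda^{q-4}\|f\|_q^q.
\end{equation}

For a nonempty subcollection $\mathcal V\subset\mathcal U$, let $f_{\mathcal V}$ be the sum of the $f_\theta$ for which $y_\theta$ belongs to every member of $\mathcal V$. By (a) and \eqref{E:approx}, $f_{\mathcal V}$ vanishes outside a $2\eta\Lambda$-narrow set. By (b),
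$$
\sum_{\mathcal V}\|f_{\mathcal V}\|_q^q\le2^M\|f\|_q^q.
$$

Fix $x$. No two of the cubes with $|\E f_\theta(x)|>b(x)$ are transversal. The corresponding points $y_\theta$ therefore form a $\delta$-isotropic subset of $Z$, which is covered by at most $M$ members of $\mathcal U$. We apply inclusion--exclusion to the sum of $\E f_\theta(x)$ over all $\theta$ with $y_\theta$ in the union of these members. Each remaining term is at most $b(x)$ in modulus, so
$$
|\E f(x)|\le2^M\max_{\mathcal V}|\E f_{\mathcal V}(x)|+O(\delta^{-6})\,b(x).
$$
Bounding the maximum by the $\ell^q$ sum and using \eqref{E:broad}, we obtain
$$
\mathbf A\le4^M(2\eta)^{1-4/q}\mathbf A+C_\delta.
$$
Since $q>4$ and $M$ is independent of $\eta$, we can choose $\eta$ so that the coefficient of $\mathbf A$ on the right is at most $\frac12$. Hence $\mathbf A\lesssim1$.
\end{proof}

\subsection*{Comparison with prior work}
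The classical approach applies Hausdorff--Young to $(\E f)^2$, and so needs bounds for the operators with kernels $D^{-\sigma}$, $\sigma<1$. For curves, the analogous bounds come from a pointwise lower bound for a Jacobian, such as that of \cite{DW}. In our setting $D$ vanishes on a hypersurface wherever $\Delta_\Gamma<0$, and we make no attempt to control how it vanishes. We study only those sets in which \emph{all} pairs fail to be transversal. Barron \cite{Ba} analyzes hyperbolic paraboloids through such sets.

For the product of two parabolas, the sets $K_Q$ correspond to horizontal and vertical strips, as in the work of Lee \cite{Lee} and Vargas \cite{Va} on the saddle. In that example the narrow sets include rectangles of every eccentricity. This makes it delicate to reach the scaling line, a difficulty that Stovall overcame for the saddle in \cite{St2}. For us, the remaining task is to replace $\Lambda$ in \eqref{E:local} by the measure of the support of $f$, which may be far smaller.

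\section{A uniform concentration estimate}\label{S:conc}

For $A\in SL_4(\R)$, let $A_\wedge$ be the induced map on $\wedge^2\R^4$; it preserves the form. We call $F\subset\Omega$ an \emph{$R$-cap with frame $A$} if
$$
\operatorname{diam}A\Gamma(F)\le R\qquad\text{and}\qquad|A_\wedge T|\le R\ \text{ on }F.
$$
Every $R$-cap is $R^2$-narrow.

We say that $f$ is \emph{$\alpha$-large} if $|\{|\E f|>\alpha\}|\ge\alpha$. If a sum of $n$ functions is $\alpha$-large, then one of them is $\frac\alpha n$-large. An $\alpha$-large function has $\|f\|_{L^1(\mu)}>\alpha$.

\begin{proposition}\label{P:conc}
There is a constant $C_0\ge1$ with the following property. Let $0<\alpha\le\frac12$, $\mu(E)\le1$ and $|f|\le\chi_E$. If $f$ is $\alpha$-large, then $E$ contains an $\alpha^{-C_0}$-cap of measure at least $\alpha^{C_0}$.
\end{proposition}

The proof makes two uses of the next lemma. Each time, we pass from many degenerate tuples of points to a single convex body, in the spirit of Gressman's work on determinant functionals \cite{Gr1}.

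\begin{lemma}\label{L:tuples}
Let $\mu(E)\le1$, and suppose that $|f|\le\chi_E$ and $f$ is $\beta$-large. Let $X\subset E^k$. If the pushforward of $\mu^k|_X$ under $(u^1,\dots,u^k)\mapsto\sum_i\Gamma(u^i)$ has a density bounded by $10^{-4}\beta^{2k+1}$, then $\mu^k(E^k\setminus X)\ge\beta^k/2$.
\end{lemma}

\begin{proof}
Write $(\E f)^k=G+G'$, where $G$ is the contribution of $X$. The pushforward has mass at most one, so Plancherel gives $\|G\|_2^2\le(2\pi)^410^{-4}\beta^{2k+1}<\beta^{2k+1}/4$. Also $\|G'\|_\infty\le\mu^k(E^k\setminus X)$. If the conclusion failed, we would have $|G|>\beta^k/2$ on a set of measure at least $\beta$, contradicting the bound for $\|G\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:conc}]
\emph{Step 1: a narrow set.} We first show that $E$ contains an $O(\alpha^{-15})$-narrow set of measure at least $\alpha^7/14$.

Let $X\subset E^7$ consist of the tuples with $D(u^i,u^j)>\Lambda_1$ for some $i,j$. By \eqref{E:density}, and since $\mu(E)\le1$, the pushforward of $\mu^7|_X$ has density $O(1/\Lambda_1)$. Take $\Lambda_1$ to be a large multiple of $\alpha^{-15}$. Lemma~\ref{L:tuples} gives $\mu^7(E^7\setminus X)\ge\alpha^7/2$.

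Among any seven vectors in $\wedge^2\R^4$, one is a linear combination of the others with coefficients in $[-1,1]$. By symmetry and Fubini's theorem, there are $u^1,\dots,u^6$ with all $D(u^i,u^j)\le\Lambda_1$ such that
$$
\Big\{u\in E:T(u)=\sum_{i\le6}c_iT(u^i)\text{ for some }c\in[-1,1]^6\Big\}
$$
has measure at least $\alpha^7/14$. This set is $36\Lambda_1$-narrow.

\emph{Step 2: coordinates.} As long as the remaining part of $f$ is $\frac\alpha2$-large, apply Step 1 with $\frac\alpha2$ in place of $\alpha$ and remove the resulting set. The process stops after $O(\alpha^{-7})$ steps, and the remainder is not $\frac\alpha2$-large. Consequently there is a $\Lambda$-narrow set $F_1\subset E$, with $\Lambda\sim\alpha^{-15}$, such that $f\chi_{F_1}$ is $c\alpha^8$-large for some $c\gtrsim1$.

Take $Y$ from Lemma~\ref{L:norm} for $F_1$. By \eqref{E:minors} and (O1), $\Omega$ is covered, up to a null set, by $O(1)$ open definable sets $\Omega'$, on each of which some pair $y=(Y_j,Y_l)$ is a $C^1$ coordinate system with
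$$
d\mu=w(y)\,dy,\qquad 0<w\le5\Lambda.
$$
Thus there are $\beta\sim\alpha^8$ and a subset $F_2$ of $F_1$, lying in one $\Omega'$, such that $f\chi_{F_2}$ is $2\beta$-large. From now on we use $y$ as the parameter, so that $F_2\subset[-4,4]^2$.

The part of $F_2$ where $w<\beta/100$ has measure less than $\beta$. Let $F$ be the rest of $F_2$; then $f\chi_F$ is $\beta$-large. Writing $X_a=\partial\Gamma/\partial y_a$, we have
\begin{equation}\label{E:w}
T=\pm\frac{X_1\wedge X_2}{w},\qquad\frac\beta{100}\le w\le5\Lambda\quad\text{on }F.
\end{equation}

\emph{Step 3: the frame.} Let $X\subset F^5$ consist of the tuples $(y^1,\dots,y^5)$ for which some four of the ten vectors $X_a(y^i)$ have a determinant exceeding $\Lambda_2$ in modulus. Such a determinant is the Jacobian of $\sum_i\Gamma(y^i)$ in four of the ten variables. Change these four variables, using (O1), and integrate the other six over $[-4,4]^6$. This shows that the pushforward of $\mu^5|_X$ has density $O(\Lambda^5/\Lambda_2)$. Take $\Lambda_2$ to be a large multiple of $\Lambda^5\beta^{-11}$. Lemma~\ref{L:tuples} gives $\mu^5(F^5\setminus X)\ge\beta^5/2$.

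For a tuple in $F^5\setminus X$, choose from the ten vectors a basis of their span having maximal volume. By Cramer's rule, all ten are combinations of this basis with coefficients in $[-1,1]$. The basis involves at most four of the five points.

By symmetry, pigeonholing and Fubini's theorem, we obtain fixed independent vectors $v_1,\dots,v_m$, $m\le4$, and a set $F'\subset F$ with $\mu(F')\gtrsim\beta^5$, on which
$$
X_1,X_2\in\Big\{\sum_jc_jv_j:|c_j|\le1\Big\}.
$$
If $m=4$, then $|\det(v_1,\dots,v_4)|\le\Lambda_2$. By adding vectors if $m<4$, and by lengthening or reversing one if $m=4$, we may assume that $m=4$ and $\det(v_1,\dots,v_4)=\Lambda_2$.

Let $A=\Lambda_2^{1/4}[v_1\,v_2\,v_3\,v_4]^{-1}\in SL_4(\R)$. Then $F'$ lies in the definable set
$$
O=\{y\in y(\Omega'):|AX_1(y)|,\,|AX_2(y)|\le2\Lambda_2^{1/4}\}.
$$
By \eqref{E:w}, $|A_\wedge T|\lesssim\Lambda_2^{1/2}/\beta$ on $F'$.

\emph{Step 4: the cap.} Divide $[-4,4]^2$ into closed squares of side $\rho$. By (O2), the boundary of $O$ meets $O(1/\rho)$ of them, and the part of $F'$ in those squares has measure $O(\Lambda\rho)$. Take $\rho$ to be a small multiple of $\beta^5/\Lambda$. Then at least half of $\mu(F')$ lies in squares contained in $O$, so one such square $S$ has $\mu(F'\cap S)\gtrsim\rho^2\beta^5$.

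Integrating along segments in $S$ gives $\operatorname{diam}A\Gamma(S)\lesssim\Lambda_2^{1/4}$. The quantities $\Lambda$, $\Lambda_2$, $\beta^{-1}$ and $\rho^{-1}$ are all bounded by fixed powers of $\alpha^{-1}$, so $F'\cap S$ is the required cap.
\end{proof}

\section{Weak interaction and summation}\label{S:sum}

We measure the distance between frames by
$$
d(A,A')=\max\big(\|AA'^{-1}\|,\|A'A^{-1}\|\big)\ge1,
$$
so that $d(A,A'')\le d(A,A')\,d(A',A'')$. If $F,F'$ are $R$-caps with frames $A,A'$, then
\begin{equation}\label{E:near}
D(u,v)=|\ip{A_\wedge T(u)}{A_\wedge T(v)}|\le R^2d(A,A')^2,\qquad u\in F,\ v\in F'.
\end{equation}
Thus Theorem~\ref{T:local} applies to unions of caps with nearby frames. For distant frames we have the following decay.

\begin{lemma}\label{L:weak}
Let $R\ge2$, and let $F,F'$ be $R$-caps of measure at most one, with frames $A,A'$. If $|f|\le\chi_F$ and $|f'|\le\chi_{F'}$, then
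$$
\big|\{|\E f|>R^{-1}\}\cap\{|\E f'|>R^{-1}\}\big|\lesssim\frac{R^{30}}{d(A,A')}.
$$
\end{lemma}

We also need a way to sort frames into well separated clusters. The next lemma plays the role of the sparse covering in \cite{Tao}. Its proof is a standard ball-growing argument (cf.\ \cite{LS}).

\begin{lemma}\label{L:sparse}
Let $A_1,\dots,A_n\in SL_4(\R)$, $k\in\mathbb N$ and $H\ge1$. The indices can be partitioned into $m\le1+n^{1/k}\log n$ classes, and each class into clusters, so that:
\begin{enumerate}
\item[(i)] $d(A_i,A_j)\le H^{2k}$ if $i,j$ are in the same cluster;
\item[(ii)] $d(A_i,A_j)>H$ if $i,j$ are in different clusters of the same class.
\end{enumerate}
\end{lemma}

We prove both lemmas after deducing the theorem from them.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By the Marcinkiewicz interpolation theorem \cite[Ch.~V]{SW}, and since $p<q$ in \eqref{E:ext}, it is enough to prove the restricted weak type estimate for every $q>4$. That estimate is invariant under $\Gamma\mapsto c\Gamma$, which multiplies $\mu$ by $c^{4/3}$. We may therefore assume that $\mu(E)=1$ and $|f|\le\chi_E$, and we must show that
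\begin{equation}\label{E:goal}
|\{|\E f|>\alpha\}|\lesssim\alpha^{-q}.
\end{equation}
Since $|\E f|\le1$, it suffices to treat $\alpha\le\frac12$.

Put $R=(2/\alpha)^{C_0}$. As long as the remaining part of $f$ is $\frac\alpha2$-large, use Proposition~\ref{P:conc} to remove an $R$-cap of measure at least $1/R$. This gives
$$
f=f_0+\sum_{i=1}^nf_i,\qquad n\le R,
$$
where $|\{|\E f_0|>\alpha/2\}|<\alpha/2$, and the $f_i$, $i\ge1$, are the restrictions of $f$ to disjoint $R$-caps with frames $A_i$. We may assume that $n\ge1$.

Let $H=R^{92}$, and let $X$ be the set of $x$ at which $|\E f_i(x)|$ and $|\E f_j(x)|$ both exceed $R^{-3}$ for some $i,j\ge1$ with $d(A_i,A_j)>H$. By Lemma~\ref{L:weak}, applied with $R^3$ in place of $R$,
$$
|X|\lesssim n^2R^{90}/H\le1.
$$

Apply Lemma~\ref{L:sparse}, with $k$ to be chosen, and write $f_{\mathcal C}=\sum_{i\in\mathcal C}f_i$ for each cluster $\mathcal C$. If $x\notin X$, then within each class the indices with $|\E f_i(x)|>R^{-3}$ belong to a single cluster. Hence
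$$
\Big|\sum_{i=1}^n\E f_i(x)\Big|\le m\max_{\mathcal C}|\E f_{\mathcal C}(x)|+nR^{-3},
$$
and $nR^{-3}\le\alpha/4$. Outside a set of measure $O(1)$, then, $|\E f|>\alpha$ implies $\max_{\mathcal C}|\E f_{\mathcal C}|>\alpha/(4m)$.

By \eqref{E:near}, each $f_{\mathcal C}$ vanishes outside a $\Lambda$-narrow set, where $\Lambda=R^2H^{4k}$. Let $4<q_0\le5$. By Chebyshev's inequality, Theorem~\ref{T:local} and the disjointness of the caps,
\begin{align*}
|\{|\E f|>\alpha\}|&\lesssim_{q_0}1+\Big(\frac m\alpha\Big)^{q_0}\Lambda^{q_0-4}\sum_{\mathcal C}\|f_{\mathcal C}\|_{q_0}^{q_0}\\
&\lesssim_{k}\alpha^{-q_0}R^{\frac{10}k+(2+368k)(q_0-4)},
\end{align*}
where we used $m\lesssim_kR^{2/k}$. Recall that $R\sim\alpha^{-C_0}$. First choose $k$ so that $10C_0/k<(q-4)/2$. Then choose $q_0$ so close to $4$ that the right side is $O(\alpha^{-q})$. This proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:weak}]
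Let $\mathbb B$ be the closed unit ball of $\R^4$. Since $\operatorname{diam}A\Gamma(F)\le R$ and $\mu(F)\le1$,
$$
\big||\E f(x+h)|-|\E f(x)|\big|\le R\,|(A^T)^{-1}h|.
$$
Put $\rho=1/(2R^2)$. If $|\E f(x)|>1/R$, then $|\E f|>1/(2R)$ on $x+\rho A^T\mathbb B$. Theorem~\ref{T:local} with $q=5$ gives $\|\E f\|_5^5\lesssim R^2$, and so $|\{|\E f|>1/(2R)\}|\lesssim R^7$.

A maximal disjoint collection of these ellipsoids thus has $O(R^7\rho^{-4})=O(R^{15})$ members. By maximality, $\{|\E f|>1/R\}$ is covered by $O(R^{15})$ translates of $A^T\mathbb B$. The same holds for $f'$ and $A'$.

The volume-preserving map $(A^T)^{-1}$ sends $A^T\mathbb B$ to $\mathbb B$. It sends $A'^T\mathbb B$ to $(A'A^{-1})^T\mathbb B$, which lies in a slab of width $2/\|AA'^{-1}\|$. So any translates of $A^T\mathbb B$ and $A'^T\mathbb B$ intersect in a set of measure $O(1/\|AA'^{-1}\|)$. By symmetry, this measure is $O(1/d(A,A'))$. Summing over the $O(R^{30})$ pairs of translates proves the lemma.
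\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:sparse}]
To build one class, mark as available all indices not yet assigned to a class. Choose an available $i$, and let $N_l$ be the set of available $j$ with $d(A_i,A_j)\le H^l$. Since $\#N_0\ge1$ and $\#N_k\le n$, there is $0\le l<k$ with $\#N_{l+1}\le n^{1/k}\#N_l$. Make $N_l$ a cluster, and mark all of $N_{l+1}$ as unavailable. Repeat until no index is available.

Properties (i) and (ii) follow from the triangle inequality for $d$. The class contains at least a proportion $n^{-1/k}$ of the previously unassigned indices. After $m$ classes have been built, at most $n\exp(-mn^{-1/k})$ indices are unassigned, and this is less than one once $m>n^{1/k}\log n$.
\end{proof}

\section{Proof of Corollary~\ref{C}}\label{S:cor}

Write $q=r'$ and $p=s'$, and let $\E$ act on functions supported in $K$. The range in the corollary is $q>4$, $q\ge3p'$. The case $q=\infty$ is trivial. Since $\mu(K)<\infty$, H\"older's inequality reduces both positive statements to the case $q=3p'$.

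If $\Gamma$ is analytic near $K$, then its restriction to the interior of $K$ is definable, and Theorem~\ref{T:main} gives \eqref{E:cor}.

For the converse, choose an interior point of $K$ where $\lambda\neq0$. Differentiating $\ip PP=0$ twice shows that $\Delta_\Gamma=0$ wherever $P=0$, so $\Gamma$ is an embedding near this point. Let $f_t$ be the indicator function of the disc of small radius $t$ about it.

Then $\E f_t$ is the Fourier transform of a nonzero measure on a two-dimensional submanifold of $\R^4$. By the theorem of Agranovsky--Narayanan \cite{AN}, such a function does not belong to $L^q$ for any $q\le4$. Moreover, the image of the disc lies in a box of dimensions comparable to $t\times t\times t^2\times t^2$. Hence $\|\E f_t\|_q\gtrsim t^{2-6/q}$, while $\|f_t\|_p\sim t^{2/p}$. Letting $t\to0$ gives $q\ge3p'$.

Finally, let $\Gamma$ be smooth. Constants may now depend on $\Gamma$, $K$ and $\eps$. By modulation, it is enough to bound $\E f$ on the ball $B_R$ centered at the origin, and we may take $R$ large.

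Divide $K$ into $O(R^\eps)$ squares $S$ of side about $R^{-\eps/2}$. On each $S$, a Taylor polynomial $\Gamma_S$, of degree depending only on $\eps$, satisfies $\|\Gamma-\Gamma_S\|_{C^2(S)}\le R^{-100}$. Let $S'=\{u\in S:\lambda_\Gamma\ge R^{-10}\}$. On $S'$ we have $|\Delta_\Gamma|\ge R^{-60}$, and therefore $\lambda_\Gamma\sim\lambda_{\Gamma_S}$.

For $x\in B_R$, replacing $e^{ix\cdot\Gamma}$ by $e^{ix\cdot\Gamma_S}$ in $\E(f\chi_{S'})$ produces an error $O(R^{-99}\|f\|_1)$. Theorem~\ref{T:main} for $\Gamma_S$ thus gives
$$
\|\E(f\chi_{S'})\|_{L^q(B_R)}\lesssim\|f\|_p.
$$
On the rest of the square, $\mu(S\setminus S')\lesssim R^{-10}$, so
$$
\|\E(f\chi_{S\setminus S'})\|_{L^q(B_R)}\lesssim R^{4/q-10/p'}\|f\|_p\le\|f\|_p.
$$
Summing over the squares completes the proof. \qed

\end{document}
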